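\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\U{\boldsymbol{\mathcal E}}
\def\Kb{\mathbf K}
\def\Lb{\mathbf L}
\def\Hb{\mathbf H}
\def\Cb{\bar{\mathbf C}}
\def\Vb{\mathbf V}
\def\Tb{\mathbf T}
\def\Nb{\mathbf N}
\def\bt{\mathbf u}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\m{\mathbf m}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\Oc{\mathcal O}
\def\Mc{\mathcal M}
\def\Sen{\mathfrak S}
\def\gen{\mathfrak g}
\def\pen{\mathfrak p}
\def\aen{\mathfrak a}
\def\men{\mathfrak m}
\def\sK{\mathsf K}
\def\sS{\mathsf S}
\def\sh{\mathsf h}
\def\Hi{\mathrm{Hilb}}
\def\ad{\mathrm{ad}}
\def\Nm{\mathrm{Nm}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}
\def\taub{\boldsymbol\tau}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
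\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\title[Integral elliptic Hall algebra and Hilbert schemes]
{The integral elliptic Hall algebra, nested Hilbert schemes and the K-theory of the commuting variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, without localization, the convolution algebra generated by the tautological bundles and the structure sheaves of all the nested Hilbert schemes of $\A^2$. It is an explicit integral form of the elliptic Hall algebra, and it remains so under every specialization for which the convolution operators are defined. This extends a theorem of Schiffmann and Vasserot for generic parameters. We also prove their conjecture that the equivariant $K$-theory of the commuting variety is torsion free, and we describe this algebra over $\Z[q^{\pm1},t^{\pm1}]$ by generators, by a basis, and as a shuffle algebra. On an arbitrary smooth surface, we show that the nested Hilbert schemes are the kernels of the induction functors of the symmetric groups.
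\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

\paragraph{\textbf{0.1.}}
Let $\Hi_n$ be the Hilbert scheme of $n$ points of the complex affine plane, and let $Z_{m,n}\subset\Hi_m\times\Hi_n$ be the scheme of nested pairs of ideals. Nakajima \cite{Na} and Grojnowski \cite{Gr} used correspondences between nested ideals to turn the homology of the Hilbert schemes into the Fock space of a Heisenberg algebra. The counterpart of this result in equivariant $K$-theory is due to Schiffmann and Vasserot \cite{SV}, see also \cite{FT}. Put
$$T=(\C^*)^2,\qquad R=\Z[q^{\pm1},t^{\pm1}],\qquad \Kb=\Q(q,t),\qquad \Lb_R=\bigoplus_nK^T(\Hi_n),$$
and write $\Lb_A=\Lb_R\otimes_RA$ for an $R$-algebra $A$. Let $\U$ be the elliptic Hall algebra over $\Kb$ with the central charge used in \cite{SV}. It has generators $\bt_{r,d}$, $(r,d)\in\Z^2\setminus\{0\}$. Those with $r>0$, resp.\ $r\geqslant0$, generate a subalgebra $\U^>$, resp.\ $\U^\geqslant$.

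\begin{theo}[Schiffmann--Vasserot]\label{T:SV}
There is an isomorphism $\Omega$ from $\U$ onto the subalgebra of $\End_\Kb(\Lb_\Kb)$ generated by the tautological classes on the smooth varieties $Z_{n+1,n}$, $Z_{n,n}$ and $Z_{n,n+1}$.
\end{theo}

In this theorem the parameters are generic and the singular nested Hilbert schemes are left out. It is asked in \cite[\S0.1]{SV} whether the classes $[\Oc_{Z_k}]=\prod_n[\Oc_{Z_{n+k,n}}]$ belong to the image of $\Omega$ when $|k|>1$. The two restrictions are related. Over $R$, the classes on $\Hi_n$ which are created from the vacuum by the smooth correspondences have a rank divisible by $n!$, so even $[\Oc_{\Hi_n}]$ is missed.

We remove both restrictions. For a commutative $R$-algebra $A$, let $\Hb^\geqslant_A\subset\End_A(\Lb_A)$ be the $A$-algebra generated by the $[\Oc_{Z_k}]$ with $k>0$ and by the exterior powers of the tautological bundle $\taub$ and of its dual. For $k<0$ the correspondence is not proper over its target. We will see that the smallest ring over which all the $[\Oc_{Z_k}]$ act is
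$$R'=R\big[(1-q^k)^{-1},(1-t^k)^{-1}\,;\,k\geqslant1\big].$$
If $A$ is an $R'$-algebra, let $\Hb_A$ be generated by $\Hb_A^\geqslant$ and the $[\Oc_{Z_k}]$ with $k<0$.

For each primitive $\x\in\Z^2$ the elements $\bt_\x,\bt_{2\x},\dots$ commute. We regard them as the power sums in a copy of the ring of symmetric functions, after a shift by constants if $\x=(0,\pm1)$. The ordered products of Schur functions, one for each $\x$, form a basis of $\U$, see Section 1.2. Let $\U_{R'}$ be its $R'$-span. Let $\U^>_R$ and $\U_R^\geqslant$ be the $R$-spans of the basis elements which lie in $\U^>$ and $\U^\geqslant$. Here is our first main result.

\begin{theo}\label{T:main} The following hold.
\begin{enumerate}
\item[(a)] An element of $\U^\geqslant$ preserves $\Lb_R$ if and only if it lies in $\U^\geqslant_R$. An element of $\U$ preserves $\Lb_{R'}$ if and only if it lies in $\U_{R'}$. In particular $\U_R^>$, $\U_R^\geqslant$ and $\U_{R'}$ are algebras.
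\item[(b)] For every commutative $R$-algebra $A$, the map $\Omega$ yields an isomorphism $\U_R^\geqslant\otimes_RA\simeq\Hb_A^\geqslant$.
\item[(c)] For every commutative $R'$-algebra $A$, it yields an isomorphism $\U_{R'}\otimes_{R'}A\simeq\Hb_A$.
\end{enumerate}
\end{theo}

Part (b) covers roots of unity, positive characteristic, and non-equivariant $K$-theory with integer coefficients. Part (c) covers resonant parameters such as $q^at^b=1$. For $A=\Kb$ it answers the question above. More precisely, the structure sheaves obey formulas of the same shape as Nakajima's, and these come from a statement which is valid on any surface. For a smooth quasi-projective surface $S$ with Hilbert schemes $S^{[n]}$, let $\Psi_n:D^b_{\Sen_n}(S^n)\to D^b(S^{[n]})$ be the McKay equivalence, normalized as in Section 2.2.

\begin{theo}\label{T:nested} Let $k\geqslant1$. The following hold.
\begin{enumerate}
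\item[(a)] The nested Hilbert scheme $Z_{n+k,n}$ of $S$ is smooth over the stack of sheaves of length $k$ on $S$.
\item[(b)] For $\mathcal G\in D^b_{\Sen_n}(S^n)$ there is a natural isomorphism
$$\Oc_{Z_{n+k,n}}\star\Psi_n(\mathcal G)\simeq
\Psi_{n+k}\big(\Ind_{\Sen_k\times\Sen_n}^{\Sen_{n+k}}(\Oc_{S^k}\boxtimes\mathcal G)\big).$$
\item[(c)] For $S=\A^2$ we have, as operators on $\Lb_\Kb$,
\begin{align*}
1+\sum_{k\geqslant1}[\Oc_{Z_k}]z^k&=\exp\Big(-\sum_{l\geqslant1}(-1)^l\,\Omega(\bt_{l,l})\frac{z^l}{l}\Big),\\
1+\sum_{k\geqslant1}[\Oc_{Z_{-k}}]z^k&=\exp\Big(-\sum_{l\geqslant1}\Omega(\bt_{-l,0})\frac{z^l}{l}\Big).
\end{align*}
\end{enumerate}
\end{theo}

So the nested Hilbert schemes give kernels for the induction functors which underlie the categorical Heisenberg actions of \cite{CL}, \cite{Kr1}. The proof of (b) combines (a) with theorems of Haiman \cite{H1} and Ginzburg \cite{Gi}. We do not construct an analogue of the whole algebra $\U$ for a general surface.

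Sempliner and Yang have recently proved that the commuting scheme is normal and Cohen--Macaulay \cite{SY}. By (a) the same holds for $Z_{n+k,n}$, compare \cite{RS} for the case $n=2$. We use \cite{SY} only to identify these schemes with their normalizations. If their structure sheaves are read as those of the normalizations, all our theorems are independent of \cite{SY}.

\vspace{.1in}

\paragraph{\textbf{0.2.}}
Put $G_n=GL_n$ and $\gen_n=\mathfrak{gl}_n$, and let $C_n\subset\gen_n^2$ be the commuting scheme. In \cite[\S7]{SV} the sum
$$\Cb_R=\bigoplus_n\Cb_R^n,\qquad\Cb_R^n=K^{G_n\times T}(C_n),$$
is given a Hall product and an action $\rho$ on $\Lb_R$. The direct image by $C_n\subset\gen_n^2$ is a map
$$\iota:\Cb^n_R\to\Vb_n=R[z_1^{\pm1},\dots,z_n^{\pm1}]^{\Sen_n}.$$
The second main result of \cite{SV} identifies $\U^>$ with the subalgebra of $\Cb_R\otimes\Kb$ generated in degree one, modulo torsion. It is conjectured in \cite[\S7.9]{SV}, with complex coefficients, that $\Cb_R^n$ is a torsion free $\Vb_n$-module.

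Several parts of this picture have been completed since. Varagnolo and Vasserot \cite{VV} proved the torsion freeness for the semi-nilpotent commuting variety, where one matrix is nilpotent. This gives the conjecture after tensoring by $\Kb$. Negu\c t proved that $\Cb_R\otimes\Kb$ is generated in degree one \cite{N1}, \cite{N2}. He then computed the semi-nilpotent algebra over $R$, and posed the problem of describing $\Cb_R$ itself \cite[Problem 1.3]{N3}. See \cite{JN} for an extension of his shuffle description to quivers. P\u adurariu and Toda \cite{PT} computed, modulo torsion, the $K$-theory of the quasi-BPS categories of coprime rank and degree, which are summands of $\Cb_R$. Categorical versions of the generators of $\U^>$ are studied in \cite{BLM}. In rational Borel--Moore homology the unlocalized algebra was computed by Davison \cite{Da}.

Our second main result settles the conjecture, over $\Z$, and the problem.

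\begin{theo}\label{T:comm} The following hold.
\begin{enumerate}
\item[(a)] The map $\iota$ is injective. So $\Cb_R^n$ is a torsion free $\Vb_n$-module.
\item[(b)] The map $\Omega^{-1}\rho$ is an $R$-algebra isomorphism $\Cb_R\simeq\U_R^>$. So $\Cb_R$ is a free $R$-module. As an algebra it is generated by the classes $[\Oc_{C_n}]\otimes\det^l$ with $n\geqslant1$, $l\in\Z$.
\item[(c)] The image of $\iota$ is the set of Laurent polynomials which satisfy the divisibility conditions \eqref{E:div} and the conditions obtained from them by exchanging $q$ and $t$.
\end{enumerate}
\end{theo}

\paragraph{\textbf{0.3.}}
Section 1 defines the integral forms of $\U$ and the Hecke operators attached to an arbitrary direction of $\Z^2$. Theorem \ref{T:nested} is proved in Section 2. Theorem \ref{T:main} is proved in Section 3. There we show that each coordinate of an element of $\U$ can be recovered by multiplying this element on both sides by integral operators. In Section 4 we compute $\Cb_R$ modulo torsion. In Section 5 we prove that there is no torsion, by an induction over the space of characteristic polynomials. This induction uses the freeness obtained in Section 4.

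\vspace{.1in}

\paragraph{\textbf{0.4.}}
The symbol $K^G(X)$ denotes the Grothendieck group of equivariant coherent sheaves, with integer coefficients, and $K^G_i(X)$ denotes the higher groups \cite{Th}. The constructions of \cite[\S7]{SV} apply to these groups without change. The characters $q,t$ are the weights of the coordinate functions on $\A^2$. We abbreviate
$$M=(1-q)(1-t),\qquad\xi=(qt)^{-1},\qquad(q)_n=(1-q)\cdots(1-q^n).$$

Let $\Lambda$ be the Hopf algebra of symmetric functions over $\Z$, with the notation of \cite{Mac}, and put $\Lambda_A=\Lambda\otimes A$. The adjoint of the multiplication by $f$ for the Hall pairing is $f^\perp$. For $N\in\Kb$ we put $p_k[N]=N(q^k,t^k)$, and $f[NX]$ is the image of $f$ by the $\Kb$-algebra map $p_k\mapsto p_k[N]\,p_k$. If $N\in R$ this map preserves $\Lambda_R$, and its determinant in degree $g$ is
\begin{equation}\label{E:det}
\delta_g(N)=\prod_{\lambda\vdash g}\prod_ip_{\lambda_i}[N].
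\end{equation}

\section{The elliptic Hall algebra and its Hecke operators}

\paragraph{\textbf{1.1.}}
The \emph{rank} of $(r,d)\in\Z^2$ is $r$. A \emph{direction} is a primitive vector, and $(0,\pm1)$ are the \emph{vertical} directions. Consider the algebra $\U_c$ of \cite[\S1.1]{SV}, where $c=(1,q^{1/2}t^{1/2})$. Multiply its generator of degree $(r,d)$ by $t^{-r/2}$ if $r\geqslant0$ and by $q^{r/2}$ if $r\leqslant0$, and call the result $\bt_{r,d}$. This removes the square roots from the defining relations, which become the following ones.

Generators with collinear degrees commute, except that for a direction $\x$ of rank $r>0$ and for $k\geqslant1$ we have
\begin{equation}\label{E:heis}
[\bt_{-k\x},\bt_{k\x}]=-k\,p_k[N_r/M],\qquad N_r=1+\xi+\dots+\xi^{r-1}.
\end{equation}
For a direction $\x$ let $\theta_{k\x}$ be the value of $h_k[M(\xi-1)X]$ at $p_l=\bt_{l\x}$. If $\x$ is a direction, if $\y$ is not collinear to $\x$, and if the triangle with vertices $0,\x,\x+\y$ has no interior lattice point, then
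\begin{equation}\label{E:tri}
[\bt_\y,\bt_\x]=\mathrm{sgn}(\det(\x,\y))\,\frac{\theta_{\x+\y}}{M(\xi-1)}.
\end{equation}
In \eqref{E:tri} the three degrees are lifted to a sector of angle less than $\pi$ in the universal cover of $\mathbb R^2\setminus\{0\}$. The generators correspond to the arguments in $(-\pi/2,3\pi/2]$, and a full positive turn multiplies $\bt_{r,d}$ by $(qt)^r$. This convention only contributes units of $R$.

We denote by $\U$ the $\Z^2$-graded $\Kb$-algebra with this presentation. If $\Pi$ is an open half-plane bounded by a rational line through $0$, let $\U^\Pi$ be the subalgebra generated by the $\bt_\x$ with $\x\in\Pi$.

\vspace{.1in}

\paragraph{\textbf{1.2.}}
For a direction $\x$ and $f\in\Lambda_\Kb$, let $f^\x\in\U$ be the value of $f$ at
$$p_k=\bt_{k\x}\ \ \text{if $\x$ is not vertical},\qquad
p_k=\bt_{0,\pm k}\pm\frac1{(1-q^{\pm k})(1-t^{\pm k})}\ \ \text{if }\x=(0,\pm1).$$
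Put $\Lambda^\x=\{f^\x;f\in\Lambda\}$. A \emph{standard monomial} is a finite product $\prod_\x s_{\lambda(\x)}^\x$ of Schur functions, where the directions are taken by increasing argument in $(-3\pi/2,\pi/2]$.

We use two results of Burban and Schiffmann \cite[\S\S4--6]{BS}. The first is the basis theorem for convex paths. It says that the standard monomials form a $\Kb$-basis of $\U$, and that those which involve only directions of rank $>0$, resp.\ $\geqslant0$, form a basis of $\U^>$, resp.\ $\U^\geqslant$. These bases define the modules $\U_{R'}$, $\U_R^>$, $\U_R^\geqslant$ of Section 0.1. The \emph{coefficients} of an element of $\U$ always refer to them.

The second is the action of the universal cover of $SL(2,\Z)$ on the elliptic Hall algebra with generic central charge. For $\gamma\in SL(2,\Z)$ and $\Pi=\gamma\{r>0\}$ it gives an isomorphism $\U^>\to\U^\Pi$, which moves the lifted degrees by $\gamma$. Thus $\bt_{k\x}$ goes to $c_\x^k\bt_{k\gamma\x}$ for each direction $\x$, where $c_\x$ is a power of $qt$. The derivations $[\bt_{0,\pm k},-]$ of $\U^>$ are transported by the same rule.

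\vspace{.1in}

\paragraph{\textbf{1.3.}}
Fix a direction $\y$ and a sign $\epsilon$, and put $\Pi=\{\x;\,\epsilon\det(\x,\y)>0\}$. We say that $\Pi$ is on the right of $\y$ if $\epsilon=1$, and on the left if $\epsilon=-1$. Let $\U^\Pi[m]$ be the sum of the graded pieces of $\U^\Pi$ whose degree $\x$ satisfies $|\det(\x,\y)|=m$. Put
$$\sigma_\y(\x)=\x+|\det(\x,\y)|\,\y.$$

\begin{lem}\label{L:hecke}
There are a unit $c\in R$ and actions of $\Kb[z_1^{\pm1},\dots,z_m^{\pm1}]^{\Sen_m}$ on the spaces $\U^\Pi[m]$ such that, for $k\geqslant1$,
$$[\bt_{k\y},F]=\epsilon\sum_iz_i^k\cdot F,\qquad[\bt_{-k\y},F]=-\epsilon\sum_i(c/z_i)^k\cdot F.$$
The operators $z_1\cdots z_m$ form an algebra automorphism of $\U^\Pi$. For each direction $\x\in\Pi$ it takes $\bt_{k\x}$ to $c_\x^k\,\bt_{k\sigma_\y(\x)}$, for some unit $c_\x\in R$.
\end{lem}

\begin{proof}
For $\y=(0,1)$ and $\epsilon=1$ this is the Hecke action of \cite[\S6.3]{SV}, with $c=1$. In the shuffle realization of \cite[\S10.1]{SV} it is the multiplication by symmetric Laurent polynomials. So $z_1\cdots z_m$ is the automorphism which takes each generator $\bt_{1,l}$ to $\bt_{1,l+1}$, hence $\bt_{r,d}$ to $\bt_{r,d+r}$. The case $\epsilon=1$ follows by the $SL(2,\Z)$ symmetry, after rescaling the $z_i$ by a unit. For $\epsilon=-1$, apply this case to $-\y$ and replace $z_i$ by $c/z_i$.
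\end{proof}

We call this automorphism the \emph{shear towards} $\y$. It preserves the angular order of the directions of $\Pi$.

Let $\ad_\y:\Lambda_\Kb\to\End_\Kb(\U)$ be the algebra homomorphism such that $\ad_\y(p_k)=[\bt_{k\y},-]$. It is the adjoint action of a Hopf algebra. In Sweedler's notation,
\begin{equation}\label{E:ad}
\ad_\y(f)(F)=\sum f_{(1)}^\y\,F\,\big(f_{(2)}[-X]\big)^\y.
\end{equation}
By Lemma \ref{L:hecke} the operator $\ad_\y(f[\epsilon X])$ acts on $\U^\Pi[m]$ as $f(z_1,\dots,z_m)$. In particular
\begin{equation}\label{E:top}
\ad_\y(e_m[\epsilon X])\ \text{ is the shear on }\U^\Pi[m],\text{ and is zero on }\U^\Pi[m']\text{ for }m'<m.
\end{equation}
When $|\det(\x,\y)|=1$, the restriction of this identity to $\Lambda^\x$ is closely related to the five-term relation of Garsia and Mellit \cite{GM}.

\begin{lem}\label{L:gen}
Let $\mathcal A\subset\U$ be an $R$-subalgebra.
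\begin{enumerate}
\item[(a)] If $\mathcal A$ contains $\Lambda^{(1,l)}$ for all $l$, then it contains $\Lambda^\x$ for all $\x$ of positive rank.
\item[(b)] The same conclusion holds if $\mathcal A$ contains $\Lambda^{(0,1)}$, $\Lambda^{(0,-1)}$ and one $\Lambda^{(1,l)}$.
\end{enumerate}
The analogous statements hold in negative rank.
\end{lem}

\begin{proof}
Assume that $\mathcal A$ contains $\Lambda^\x$ and $\Lambda^\y$, and that $\x$ and $\sigma_\y(\x)$ are not vertical. Then it contains $\Lambda^{\sigma_\y(\x)}$, by \eqref{E:ad} and \eqref{E:top}. Taking $\y$ vertical reduces (b) to (a). For (a), note that a direction of rank $\geqslant2$ is the sum of two directions of positive rank with determinant $1$.
\end{proof}

\section{Nested Hilbert schemes}

\paragraph{\textbf{2.1.}}
Fix vector spaces $E_1\subset E$ of dimensions $k$ and $n+k$, and put $E_2=E/E_1$. Let $P\subset GL(E)$ be the stabilizer of $E_1$ and let $\pen$ be its Lie algebra. For $a\in\pen$ let $a_1,a_2$ be the induced endomorphisms of $E_1,E_2$. Let $\mathcal S$ be the open set of tuples $(a,b,\varphi,v)\in\pen^2\times E_2^*\times E$ such that $v$ generates $E$ under $a,b$. Put $\mu=[a,b]+v\varphi\in\pen$. The zero scheme of $\mu$ is a $P$-torsor over $Z_{n+k,n}$, by the description of $\Hi_{n+k}$ recalled in \cite[\S7.5]{SV}. Set
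$$\mathcal T=\{(c,a',b')\in\pen\times\gen_k^2\,;\,c_1=[a',b']\}.$$
The equation $c=0$ defines the closed subscheme $C_k\subset\mathcal T$.

\begin{lem}\label{L:smooth}
The $P$-equivariant map $\phi=(\mu,a_1,b_1):\mathcal S\to\mathcal T$ is smooth.
\end{lem}

\begin{proof}
We use the usual stability argument for quiver varieties. Both sides are smooth over $\gen_k^2$, so it is enough to see that the relative differential is onto. Its target is $\Hom(E_2,E)$. Its image contains the elements
$$\alpha b_2-b\alpha+a\beta-\beta a_2+v\psi,\qquad\alpha,\beta\in\Hom(E_2,E),\quad\psi\in E_2^*.$$
If $\nu\in\Hom(E,E_2)$ is orthogonal to all of them for the trace, then $\nu a=a_2\nu$, $\nu b=b_2\nu$ and $\nu(v)=0$. Since $v$ generates $E$, we get $\nu=0$.
\end{proof}

Hence the map $\kappa:Z_{n+k,n}\to[C_k/G_k]$ which takes $I\subset J$ to $J/I$ is smooth. On a general surface $S$, a zero-cycle has an analytic neighborhood isomorphic to a neighborhood of a zero-cycle of $\A^2$. Theorem \ref{T:nested}(a) follows.

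\begin{cor}\label{C:rho}
For an equivariant coherent sheaf $\mathcal F$ on $C_k$, the operator $\rho([\mathcal F])$ is the convolution with $\kappa^*\mathcal F$. In particular $\rho([\Oc_{C_k}])=[\Oc_{Z_k}]$.
\end{cor}

\begin{proof}
Let $\mathcal V$ be an equivariant vector bundle on $\Hi_n$. By \cite[\S7.6]{SV}, the class $\rho([\mathcal F])[\mathcal V]$ is the direct image of the derived pull-back of $\mathcal F\boxtimes\mathcal V$ by a map $\mathcal S\to\mathcal T'$. A point of $\mathcal T'$ is a point $(c,a',b')$ of $\mathcal T$ together with a stable quadruple on $E_2$ with moment $c_2$. Both $\mathcal S$ and $\mathcal T'$ are smooth over $\mathcal T$, by Lemma \ref{L:smooth} and its case $k=0$. Locally on $\mathcal T'$, the sheaf $\mathcal F\boxtimes\mathcal V$ is a sum of copies of the pull-back of $\mathcal F$. So the higher derived pull-backs vanish, and the remaining term is $\kappa^*\mathcal F\otimes\mathcal V$.
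\end{proof}

\paragraph{\textbf{2.2.}}
Let $X_n\subset S^{[n]}\times S^n$ be the isospectral Hilbert scheme, that is, the reduced fiber product over the symmetric power $S^{(n)}$. The functor $\Psi_n$ is the derived pull-back to $X_n$, followed by the direct image to $S^{[n]}$ and by the $\Sen_n$-invariants. It is an equivalence, see \cite{BKR}, \cite{H1}, \cite{Kr2}. We need the following two theorems, for $S=\A^2$.

\begin{itemize}
\item (Haiman \cite[\S3]{H1}) The scheme $X_n$ is finite and flat over $\Hi_n$. The derived direct image of the structure sheaf by $Z_{n+1,n}\times_{\Hi_n}X_n\to X_{n+1}$ is $\Oc_{X_{n+1}}$.
\item (Ginzburg \cite[\S\S3.4, 4.5]{Gi}) Let $\widetilde C_k$ be the derived zero locus in $G_k\times_B\mathfrak b^2$ of the commutator, viewed as a map to the nilradical of $\mathfrak b$. The derived direct image of its structure sheaf to $\gen_k^2\times S^k$ is the structure sheaf of the normalization of $(C_k\times_{S^{(k)}}S^k)_{\rm red}$.
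\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:nested}(b)]
Let $Y$ be the normalization of $(Z_{n+k,n}\times_{S^{(k)}}S^k)_{\rm red}$, so that $Y/\Sen_k=Z_{n+k,n}$. Consider the proper $\Sen_k\times\Sen_n$-equivariant map
$$\pi:W=Y\times_{S^{[n]}}X_n\to S^{[n+k]}\times S^{n+k}.$$
We claim that the unit $\Oc\to R\pi_*\Oc_W$ induces an isomorphism
\begin{equation}\label{E:W}
\Oc_{X_{n+k}}\simeq R\pi_*\Oc_W.
\end{equation}
This is local over $S^{(n+k)}$, so we may assume that $S=\A^2$.

Let $\widetilde Z$ be the derived fiber product of $Z_{n+k,n+k-1},\dots,Z_{n+1,n}$ over the intermediate Hilbert schemes. By Lemma \ref{L:smooth} for $k=1$, each factor is cut out transversally by the entries of $\mu$ which are not identically zero. Imposing these equations one step after the other, we find that $\widetilde Z$ classifies the points of $\mathcal S$ with a complete flag of $E_1$ stable by $a,b$, subject to the derived equation $\mu=0$. Here $\mu$ takes its values in the elements of $\pen$ whose restriction to $E_1$ is strictly triangular. In other words
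$$\widetilde Z=[(\mathcal S\times_{\mathcal T}\widetilde C_k)/P].$$
The map $\phi$ is smooth, so the base change by $\phi$ commutes with direct images and with normalization. By Ginzburg's theorem, the derived direct image of $\Oc_{\widetilde Z}$ to $\Hi_{n+k}\times\Hi_n\times S^k$ is the direct image of $\Oc_Y$. Therefore $R\pi_*\Oc_W$ is the derived direct image of the structure sheaf of $\widetilde Z\times_{\Hi_n}X_n$. By base change and $k$ applications of Haiman's theorem, it is isomorphic to $\Oc_{X_{n+k}}$. A sheaf of algebras which is cyclic as a module is generated by its unit. This proves \eqref{E:W}.

Being canonical, the isomorphism \eqref{E:W} is equivariant. Pull $\mathcal G$ back to $W$ and to $X_{n+k}$, push it to $S^{[n+k]}$, and take the invariants under $\Sen_k\times\Sen_n$. The two results agree by the projection formula. The first one is the left hand side of (b), by flat base change. The second one is the right hand side, by Frobenius reciprocity.
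\end{proof}

\paragraph{\textbf{2.3.}}
Now let $S=\A^2$. We identify $\Lb_\Kb$ with $\Lambda_\Kb$ so that the class of the fixed point $I_\lambda$ is the modified Macdonald polynomial $\widetilde H_\lambda$. This is the McKay equivalence followed by the Frobenius character, see \cite[\S5.4]{H2}. Hence
\begin{equation}\label{E:lattice}
\Lb_R=\{f[X/M]\,;\,f\in\Lambda_R\},\qquad\Lb_{R'}=\Lambda_{R'},
\end{equation}
where the second equality comes from \eqref{E:det}. From now on we omit $\Omega$. By \cite[\S\S3.4, 4.4, 4.7]{SV} we have
\begin{equation}\label{E:fock}
\bt_{k,0}=p_k[X/M],\qquad\bt_{-k,0}=-p_k^\perp,\qquad f^{(0,1)}=f[\taub],\qquad f^{(0,-1)}=f[-\taub^*].
\end{equation}
The last two operators are the tensor products by the classes obtained from $\taub$, $-\taub^*$ through the $\lambda$-ring structure. Let $\nabla$ be the tensor product by $\det\taub$. The conjugation by $\nabla$ takes $\bt_{r,d}$ to $\bt_{r,d+r}$.

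\begin{proof}[Proof of Theorem \ref{T:nested}(c)]
Let $\psi(s_\nu)\in\Lb_R$ be the class of $\Psi_n(V_\nu\otimes\Oc)$, where $V_\nu$ is the irreducible $\Sen_n$-module attached to $\nu$. Extend $\psi$ by linearity. By \cite{H1} the fiber of $\psi(f)$ at $I_\lambda$ is $\langle f,\widetilde H_\lambda\rangle$. The localization theorem and the Cauchy formula for the $\widetilde H_\lambda$, see \cite[Theorem 1.1]{GHT}, give
$$\psi(s_\nu)=\nabla\big(s_{\nu'}[X/M]\big),\qquad\chi(\psi(f)\otimes g)=\langle f,g\rangle\quad\text{for }g\in\Lb_\Kb.$$
Part (b) says that $[\Oc_{Z_k}]\psi(f)=\psi(h_kf)$. The operator $[\Oc_{Z_{-k}}]$ is the transpose of $[\Oc_{Z_k}]$ for the pairing $\chi(-\otimes-)$. Therefore
\begin{equation}\label{E:OZ}
[\Oc_{Z_k}]=\nabla\,e_k[X/M]\,\nabla^{-1}=e_k^{(1,1)},\qquad
[\Oc_{Z_{-k}}]=h_k^\perp=(-1)^ke_k^{(-1,0)}.
\end{equation}
These are the required formulas.
\end{proof}

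Together with Corollary \ref{C:rho}, this computes $[\Oc_{C_k}]$ in the elliptic Hall algebra. See \cite{Gi}, \cite{GZ} for earlier formulas for this class in terms of Macdonald polynomials and of shuffle algebras.

\begin{rem}
By \eqref{E:lattice} and \eqref{E:OZ}, all the $[\Oc_{Z_k}]$ preserve $\Lb_{R'}$. Conversely, assume that they preserve $\Lb_A$ for a ring $R\subset A\subset\Kb$. Then $A$ contains $p_k^\perp h_k[X/M]=1/p_k[M]$ for all $k$. So $A\supset R'$.
\end{rem}

\section{The convolution algebra and the construction of the isomorphism}

\paragraph{\textbf{3.1.}}
We first exhibit enough integral operators.

\begin{prop}\label{P:int} Let $f\in\Lambda$ and let $\x$ be a direction.
\begin{enumerate}
\item[(a)] The operator $f^\x$ preserves $\Lb_{R'}$. If $\x$ has rank $\geqslant0$, it preserves $\Lb_R$.
\item[(b)] If $\x$ has rank $<0$, the operator $f[MX]^\x$ preserves $\Lb_R$.
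\end{enumerate}
\end{prop}

\begin{proof}
For the four directions $(\pm1,0)$, $(0,\pm1)$, part (a) follows from \eqref{E:lattice} and \eqref{E:fock}. Lemma \ref{L:gen} gives the other ones.

Let $\mathcal D$ be the span of the homogeneous operators on $\Lambda_\Kb$ of the form $\sum_\lambda a_\lambda\,s_\lambda[MX]^\perp$, where $a_\lambda\in\Lambda_R$ and the sum may be infinite. They preserve $\Lb_R$ by \eqref{E:lattice}. If $\lambda\neq\emptyset$ then $s_\lambda[MX]$ vanishes at $q=1$ and at $t=1$, so it lies in $M\Lambda_R$. The rule $g^\perp\circ a=\sum(g_{(1)}^\perp a)\,g_{(2)}^\perp$ shows that $\mathcal D$ is an algebra and that $[\mathcal D,\mathcal D]\subset M\mathcal D$. Hence $M^{-1}\mathcal D$ is a Lie algebra.

It contains $\bt_{\pm1,0}$. It contains $\bt_{0,\pm1}$ too, because Macdonald's eigenvalue formulas, in the form of \cite[Theorem 1.2]{GHT}, give
$$\bt_{0,1}=-\frac1M\sum_{k\geqslant0}(-1)^ke_k\,h_k[MX]^\perp,\qquad
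\bt_{0,-1}=\frac{qt}M\sum_{k\geqslant0}(-\xi)^kh_k\,e_k[MX]^\perp.$$
By \eqref{E:tri} and Euclid's algorithm, it contains $\bt_\y$ for every direction $\y$. Choose $\y$ with $\det(\x,\y)=1$. Then $\theta_{k\x}$ is a unit multiple of $M(\xi-1)[\bt_{k\x-\y},\bt_\y]$. So it belongs to $\mathcal D$.

Thus $f[M(\xi-1)X]^\x$ preserves $\Lb_R$ for all $f$. If $f$ has degree $g$, Cramer's rule shows that the matrix entries of $f[MX]^\x$ in a basis of $\Lb_R$ lie in $\delta_g(\xi-1)^{-1}R$. They also lie in $R'$, by (a). In the factorial ring $R$, the element $\delta_g(\xi-1)$ is prime to all the $1-q^k$ and $1-t^k$. So the entries lie in $R$.
\end{proof}

Let $\mathcal B\subset\U$ be the $R$-algebra generated by the $f^\x$ with $\x$ of rank $\geqslant0$ and the $f[MX]^\x$ with $\x$ of rank $<0$, for $f\in\Lambda$. Let $\mathcal B'\supset\mathcal B$ be the $R'$-algebra generated by all the $f^\x$. We have just seen that $\mathcal B$ preserves $\Lb_R$ and that $\mathcal B'$ preserves $\Lb_{R'}$. Theorem \ref{T:main} will follow from the next statement.

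\begin{prop}\label{P:key}
Let $J\subset\U$ be a $\mathcal B$-sub-bimodule, and put $\aen=J\cap\Kb$.
\begin{enumerate}
\item[(a)] The coefficients of any element of $J\cap\U^\geqslant$ belong to $\aen$.
\item[(b)] If $J$ is a $\mathcal B'$-sub-bimodule, the coefficients of any element of $J$ belong to $\aen$.
\end{enumerate}
\end{prop}

The proof occupies Sections 3.2--3.4. In both cases, a term of an element $F\in J$ whose coefficient is in $\aen$ belongs to $J$, and may be subtracted from $F$. So it is enough to show that, if $F\neq0$, then \emph{one} of its nonzero coefficients lies in $\aen$.

\vspace{.1in}

\paragraph{\textbf{3.2.}}
The following lemma removes one direction from an element of $J$, at the cost of a scalar.

\begin{lem}\label{L:extract}
Let $\x$ be a direction of rank $r>0$, and let $\Pi$ be the half-plane on its left. Assume that $J$ contains $\sum_{|\lambda|\leqslant g}s_\lambda^\x F_\lambda$, where all the $F_\lambda$ belong to $\U^\Pi[m]$. Then $\delta_g(-N_r)F_\lambda\in J$ whenever $|\lambda|=g$.
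\end{lem}

\begin{proof}
Let $J'\subset\Lambda_\Kb\otimes\U^\Pi[m]$ be the inverse image of $J$ by $f\otimes F\mapsto f^\x F$. By \eqref{E:ad}, the operators $\ad_\x(f)$ and $\ad_{-\x}(f[MX])$ preserve $J$ for all $f\in\Lambda$. The first ones show that $J'$ is stable by the symmetric polynomials in $z_1,\dots,z_m$ over $R$. By \eqref{E:heis} and Lemma \ref{L:hecke}, the series $\sum_js^j\ad_{-\x}(h_j[MX])$ acts on $\Lambda_\Kb\otimes\U^\Pi[m]$ as
$$\vartheta(s)\otimes\prod_{i=1}^m\frac{(z_i-qcs)(z_i-tcs)}{(z_i-cs)(z_i-qtcs)},\qquad
\vartheta(s)=\sum_{j\geqslant0}s^j\,h_j[-N_rX]^\perp.$$
Let $G\in J'$. The coefficients of the denominator preserve $J'$. Hence
$$\prod_{i=1}^m(z_i-qcs)(z_i-tcs)\cdot\vartheta(s)G\in J'[s].$$
Here $\vartheta(s)G$ is a polynomial in $s$. The product is a polynomial in $s$ whose coefficients preserve $J'$, and whose leading coefficient is a unit of $R$. By descending induction on the power of $s$, we get $\vartheta(s)G\in J'[s]$.

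Therefore $J'$ is stable by $f[-N_rX]^\perp$ for all $f\in\Lambda$. For $f$ of degree $g$ this yields
$$\sum_{\lambda\vdash g}\langle f[-N_rX],s_\lambda\rangle\,F_\lambda\in J.$$
We conclude by Cramer's rule.
\end{proof}

\paragraph{\textbf{3.3.}}
We prove Proposition \ref{P:key} for $F\in J\cap\U^>$, by induction on the number of directions which occur in $F$. If there is none, then $F\in\aen$. Assume that $F$ is not a scalar.

Apply \eqref{E:top} with $\y=(0,1)$. It replaces $F$ by the shear of its component of highest rank. Repeating this, we may assume that all the directions of $F$ have positive slope. Next apply \eqref{E:top} with $\y=(1,0)$ to the upper half-plane. This makes $F$ homogeneous for the $\Z^2$-grading. These operations keep $F$ nonzero and in $J\cap\U^>$. They do not increase the number of directions, and the new coefficients are unit multiples of some of the old ones.

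Let $\x=(r,d)$ be the direction of smallest slope in $F$. Write $F=\sum_\lambda s^\x_\lambda F_\lambda$, where the $F_\lambda$ involve only the other directions. Choose $\lambda$ of maximal size $g$ with $F_\lambda\neq0$, and let $a$ be a nonzero coefficient of $F_\lambda$.

For each $j\geqslant0$, the $j$-th shear of $F$ towards $(1,0)$ belongs to $J$. It is homogeneous, and its direction of smallest slope is $(r+jd,d)$. Lemma \ref{L:extract} and the induction hypothesis give
$$\delta_g(-N_{r+jd})\,a\in\aen\qquad\text{for all }j\geqslant0.$$
It remains to see that these scalars generate the unit ideal of $R$. Let $\men\subset R$ be a maximal ideal, and let $\ell$ be the cardinality of the finite field $R/\men$. Since $r$ and $d$ are coprime, we can choose $j$ such that $r'=r+jd$ is prime to $\ell(\ell-1)$. Then $1+\zeta+\dots+\zeta^{r'-1}\neq0$ for every $\zeta\in(R/\men)^*$. So $\delta_g(-N_{r'})\notin\men$. Thus $a\in\aen$.

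\vspace{.1in}

\paragraph{\textbf{3.4.}}
Now let $F$ be any nonzero element of $J$. We reduce to the previous case. Put $\y=(1,-N)$ with $N\gg0$. Let $\Pi$ and $\Pi'$ be the half-planes on the right and on the left of $\y$. Then $\Pi$ contains $(0,-1)$ and the directions of $F$ of negative rank, while $\Pi'$ contains $(0,1)$ and those of positive rank. So $F\in\U^\Pi\,\U^{\Pi'}$. Write
$$F=\sum F_{m,m'},\qquad F_{m,m'}\in\U^\Pi[m]\otimes\U^{\Pi'}[m'].$$
Choose $(m,m')$ with $F_{m,m'}\neq0$ which is maximal for the product order. The constants in the definition of $f^{(0,\pm1)}$ only produce terms with smaller indices. So $F_{m,m'}$ is the sum of some of the terms of $F$, with these constants omitted.

Let $z_i$ and $w_j$ be the variables of Lemma \ref{L:hecke} for $\Pi$ and $\Pi'$. The operator $\ad_\y(f)$ acts as the supersymmetric function $f[z-w]$. Recall that $s_\nu[z-w]$, in $m_1$ variables $z$ and $m_1'$ variables $w$, vanishes if $\nu_{m_1+1}>m_1'$. Take $\nu=((m'+e)^m,(m')^e)$ with $e\gg0$. Then $\ad_\y(s_\nu)$ kills all the components of $F$ except $F_{m,m'}$. The factorization formula for supersymmetric Schur functions \cite[I.3, Example 23]{Mac} shows that $J$ contains
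$$G=(z_1\cdots z_m)^e(w_1\cdots w_{m'})^e\prod_{i,j}(z_i-w_j)\cdot F_{m,m'}.$$
For large $e$, the $e$-th shear towards $\y$ gives a positive rank to each of the finitely many directions which occur in $\prod(z_i-w_j)F_{m,m'}$. It keeps them on the same side of $\y$. So $G\in\U^>$, and the product of an ordered monomial from the first factor by one from the second factor is a standard monomial. By Section 3.3 the coefficients of $G$ lie in $\aen$.

Finally, grade $\U^\Pi[m]\otimes\U^{\Pi'}[m']$ by the rank of the first factor. The $z_i$ have degree one and the $w_j$ have degree zero. So the top component of $G$ is the image of the top component of $F_{m,m'}$ by the shear $(z_1\cdots z_m)^{e+m'}(w_1\cdots w_{m'})^e$. Hence some nonzero coefficient of $F$ lies in $\aen$. Proposition \ref{P:key} is proved.

\vspace{.1in}

\paragraph{\textbf{3.5.}}
We can now prove Theorem \ref{T:main}. For an ideal $\aen\subset R$, the set
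$$J=\{F\in\U\,;\,F(\Lb_R)\subset\aen\Lb_R\}$$
is a $\mathcal B$-sub-bimodule with $J\cap\Kb=\aen$. Propositions \ref{P:int} and \ref{P:key} give
\begin{equation}\label{E:sat}
\{F\in\U^\geqslant\,;\,F(\Lb_R)\subset\aen\Lb_R\}=\aen\,\U_R^\geqslant.
\end{equation}
The same holds for $\U$, $\Lb_{R'}$ and the ideals of $R'$. The unit ideal yields (a).

By \eqref{E:fock}, \eqref{E:OZ} and Lemma \ref{L:gen}, the generators of $\Hb_R^\geqslant$ generate the algebra $\U_R^\geqslant$. So $\U_R^\geqslant\otimes A$ maps onto $\Hb_A^\geqslant$. Let $L\subset\U_R^\geqslant$ be the span of finitely many standard monomials. The matrix entries in a basis of $\Lb_R$ are linear forms on $L$. For each maximal ideal $\men$ they have no common nonzero null vector in $L/\men L$, by \eqref{E:sat}. By Nakayama's lemma they span $\Hom_R(L,R)$. So each coordinate on $L$ is a finite $R$-linear combination of matrix entries. It follows that $L\otimes A\to\End_A(\Lb_A)$ is injective for every $A$. This proves (b). The same argument over $R'$ proves (c). \qed

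\begin{rem}
Proposition \ref{P:key}(b) also shows that each two-sided ideal of $\U_{R'}$ is generated by scalars. In particular the algebra $\U$ is simple.
\end{rem}

\section{K-theory of the commuting variety and the shuffle algebra}

\paragraph{\textbf{4.1.}}
Let $\Nb_R=\bigoplus_n\Nb_R^n$ be the equivariant $K$-theory of the varieties of pairs $(a,b)\in C_n$ with $a$ nilpotent. It is an algebra for the Hall product. For $F\in\Vb_n$ and a partition $\lambda$ of $n$, let $F_\lambda$ be the value of $F$ on the variables $x_iq^l$ with $0\leqslant l<\lambda_i$. Put
\begin{multline*}
D_\lambda=\prod_i\prod_{l=1}^{\lambda_i-1}\big((1-tq^l)(1-tq^{1-l})\big)^{\lambda_i-l}\\
\times\prod_{i<j}\prod_{l=1}^{\lambda_i-1}\prod_{l'=0}^{\lambda_j-1}(tx_i-q^{l'-l}x_j)(tx_j-q^{l-l'-1}x_i).
\end{multline*}
The conditions in Theorem \ref{T:comm}(c) are
\begin{equation}\label{E:div}
D_\lambda\ \text{ divides }\ F_\lambda\ \text{ in }R[x_1^{\pm1},x_2^{\pm1},\dots],\ \text{ for every }\lambda\vdash n.
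\end{equation}
We use the following result, see \cite[Theorem 1.4, Lemma 1.6, Definition 3.2]{N3}.

\begin{theo}[Negu\c t]\label{T:Negut} The following hold.
\begin{enumerate}
\item[(a)] The map $\Nb_R^n\to\Cb_R^n\to\Vb_n$ is injective. Its image is the set of $F$ such that $D_\lambda\prod_i(q)_{\lambda_i}$ divides $F_\lambda$ for every $\lambda\vdash n$.
\item[(b)] There is a totally ordered family of homogeneous elements $\sh_\alpha\in\Nb_R$, of positive degrees, whose ordered monomials form an $R$-basis of $\Nb_R$.
\end{enumerate}
\end{theo}

The coefficients of the characteristic polynomial of $a$ have weights $q,\dots,q^n$. Their Koszul complex is exact where $a$ is not nilpotent. Hence
\begin{equation}\label{E:koszul}
(q)_n\,\Cb_R^n\subset\Nb_R^n.
\end{equation}
Let $\Tb_n$ be the kernel of $\iota$ on $\Cb_R^n$. By Theorem \ref{T:Negut}(a), \eqref{E:koszul} and the symmetry between $a$ and $b$, we have
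\begin{equation}\label{E:tors}
\Tb_n\cap\Nb_R^n=0,\qquad(q)_n\Tb_n=(t)_n\Tb_n=0.
\end{equation}
So $\Tb_n$ is the torsion $R$-submodule of $\Cb_R^n$.

\vspace{.1in}

\paragraph{\textbf{4.2.}}
The next statement is Theorem \ref{T:comm} modulo torsion.

\begin{prop}\label{P:modtors}
The map $\rho$ induces an isomorphism $\bigoplus_n\Cb_R^n/\Tb_n\simeq\U_R^>$. This algebra is generated by the classes $[\Oc_{C_n}]\otimes\det^l$. Further, Theorem \ref{T:comm}(c) holds.
\end{prop}

\begin{proof}
The algebra $\Cb_R\otimes\Kb$ is generated in degree one by \cite{N1}, \cite{N2}, and $\iota$ is injective on it. So $\rho$ is an isomorphism $\Cb_R\otimes\Kb\to\U^>$ which respects the Hecke operators, by \cite[\S7.9]{SV}. The kernel of $\rho$ on $\Cb_R^n$ is therefore $\Tb_n$. Since $\rho(\Cb_R)$ preserves $\Lb_R$, it lies in $\U^>_R$ by Theorem \ref{T:main}(a). By Corollary \ref{C:rho} and \eqref{E:OZ} we have
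$$\rho\big([\Oc_{C_n}]\otimes{\det}^l\big)=e_n^{(1,l+1)}.$$
These elements generate $\U_R^>$, by Lemma \ref{L:gen}(a).

Let $F\in\iota(\Cb_R^n)$. By \eqref{E:koszul} and Theorem \ref{T:Negut}(a), $D_\lambda$ divides $(q)_nF_\lambda$. Since $D_\lambda$ is prime to $(q)_n$, we get \eqref{E:div}. The other conditions follow by symmetry. Conversely, assume that $F$ satisfies both families of conditions. The product $\prod_i(q)_{\lambda_i}$ divides $(q)_n$. So $(q)_nF$ lies in $\iota(\Cb_R^n)$, and likewise $(t)_nF$. This $R$-module is free, by the first part of the proof, and $(q)_n$, $(t)_n$ are coprime. Hence it contains $F$.
\end{proof}

\section{Absence of torsion}

To finish the proof of Theorem \ref{T:comm} we must show that $\Tb_n=0$. We will compare the locus where $a$ is not nilpotent with a disjoint union of punctured affine spaces, on which the second factor of $T$ acts trivially. The $K$-theory of such spaces has no $(t)_n$-torsion.

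\vspace{.1in}

\paragraph{\textbf{5.1.}}
We begin with a finiteness statement.

\begin{lem}\label{L:fg}
The $\Vb_n$-module $\Cb_R^n$ is finitely generated.
\end{lem}

\begin{proof}
The Lie algebra $\gen_n$ is a finite union of smooth locally closed Jordan classes $G_n(\mathfrak z^\circ+e)$. Here $\mathfrak z^\circ$ is the regular part of the center $\mathfrak z$ of a Levi subalgebra, and $e$ is a nilpotent element of this subalgebra. Such a class is isomorphic to $(G_n\times T)\times_H\mathfrak z^\circ$, where $H$ is the stabilizer of the pair $(\mathfrak z,e)$. The pairs $(a,b)\in C_n$ with $a$ in this class form a vector bundle over it. Their equivariant Grothendieck group is $K^H(\mathfrak z^\circ)$, which is a quotient of the representation ring of $H$. The latter is finite over $\Vb_n$ by \cite[\S3]{Se}.
\end{proof}

The maximal ideals of $\Vb_n$ have finite residue fields. So, by Nakayama's lemma, it is enough to prove that $\Tb_n=\men\Tb_n$ for every maximal ideal $\men$ of $R$. Fix $\men$, and let $k$ be the order of $q$ in $(R/\men)^*$. Put
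$$\varpi=1-q^k,\qquad O=R_\men,\qquad A=O/\varpi O.$$
Let $T_k=\mu_k\times\C^*\subset T$ be the kernel of $q^k$, and consider the $A$-modules
$$\sK_i(X)=K_i^{T_k}(X)\otimes_RO.$$
If $T$ acts on $X$, the localization sequence for $X\times(T/T_k)\subset X\times\A^1$ gives a natural exact sequence
\begin{equation}\label{E:les}
\sK_1(X)\to K^T(X)\otimes O\xrightarrow{\ \varpi\ }K^T(X)\otimes O\to\sK_0(X)\to0.
\end{equation}

If $k$ does not divide $j$, then $1-q^j$ is a unit of $O$. So $\sK_*(X)=0$ as soon as the equivariant line bundle $q^j$ is trivial on $X$. Likewise, a class induced from a proper subgroup of $\mu_k$ vanishes in $\sK_0$. By Hilbert's theorem 90, we also get $\sK_*(X)=0$ if $X$ maps equivariantly to an \'etale scheme over a field on which $\mu_k$ has no geometric fixed point.

\vspace{.1in}

\paragraph{\textbf{5.2.}}
Let $B_n$ be the affine space of monic polynomials of degree $n$ in $x$. The characteristic polynomial of $a$ is a map from the stack $\Mc=[C_n/G_n]$ to $B_n$. Let $\Mc_Y$ be its base change to a $B_n$-scheme $Y$, and let $\Mc_f$ be its fiber over a polynomial $f$ with coefficients in a field $L\supset\C$. If $f,g$ are coprime, the direct sum gives $\Mc_f\times\Mc_g\simeq\Mc_{fg}$. There are no extensions between modules with disjoint supports, so in this case the Hall product is the external product. We put
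$$\sS_j=\sK_0(\Mc_{x^j})=\Nb_R^j\otimes A.$$

Let $r_\alpha$ be the degree of $\sh_\alpha$. For a finitely supported family $\m=(m_\alpha)$ of natural numbers, put $|\m|=\sum m_\alpha r_\alpha$, and let $\sh^\m$ be the ordered product of the $\sh_\alpha^{m_\alpha}$. We forget the equivariance of these classes for the first factor of $T$. Then those with $|\m|=r$ form a $\Z[t^{\pm1}]$-basis of
$$K^{\C^*}(\Mc_{x^r})=\Nb_R^r/(1-q)\Nb_R^r.$$

Assume that $L$ is algebraically closed, and let $c=u^k\in L^*$. Given a bounded $\C^*$-equivariant complex on $\Mc_{x^r}$, translate it by $a\mapsto a+u$, and form the external product of its $k$ transforms under $\mu_k$. The result is a $T_k$-equivariant complex on $\Mc_{(x^k-c)^r}$. This is a cyclic power operation in the sense of Atiyah \cite{At}. A similar construction is used for Coulomb branches in \cite{Lo}. It is additive on exact sequences up to induced classes. So it defines an additive map
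$$\Nm_c:K^{\C^*}(\Mc_{x^r})\to\sK_0(\Mc_{(x^k-c)^r}),\qquad\Nm_c(th)=t^k\,\Nm_c(h).$$
This map does not depend on the choice of $u$, because each class in its source has a $T$-equivariant lift.

In the next lemma an \'etale $L$-scheme may have infinitely many components. Its $K$-groups are the direct sums over the components, and a class over it is given on each component separately.

\begin{lem}\label{L:fiber}
Let $f\in B_n(L)$ be fixed by $\mu_k$. Let $\bar f$ be the same polynomial over an algebraic closure $\bar L$.
\begin{enumerate}
\item[(a)] The module $\sK_0(\Mc_f)$ is the module of Galois invariants of $\sK_0(\Mc_{\bar f})$.
\item[(b)] Let $I$ be an \'etale $L$-scheme with trivial $T_k$-action, and let $U$ be a class in $\sK_0$ of $\Mc_f\times_LI$. Assume that the fibers of $U$ at the points of $I(\bar L)$ form an $A$-basis of $\sK_0(\Mc_{\bar f})$. Then the correspondence $U$ induces isomorphisms $K_i(I)\otimes A\to\sK_i(\Mc_f)$ for all $i$.
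\item[(c)] Write $\bar f=x^j\prod_{c\neq0}(x^k-c)^{n_c}$. An $A$-basis of $\sK_0(\Mc_{\bar f})$ is given by the external products
$$\eta\otimes\bigotimes_{c\neq0}\Nm_c(\sh^{\m(c)}),$$
where $\eta$ runs over a basis of $\sS_j$, and $|\m(c)|=n_c$ for each $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Stratify $\Mc_f$ by the conjugacy class of $a$. There are finitely many classes over $\bar L$. Those which are not fixed by $\mu_k$ do not contribute to $\sK_*$, by Section 5.1.

A fixed class, with field of definition $L_1$, is the class of the multiplication by $x$ on a module $\bigoplus_i(L_1[x]/f_i^{e_i})^{m_i}$. Here the pairs $(f_i,e_i)$ are distinct, and $f_i$ is either $x$, or $g(x^k)$ with $g$ monic, irreducible and $g(0)\neq0$. The group $\mu_k$ acts on this module by rescaling $x$. The stratum is a vector bundle over the classifying stack of the centralizer of $a$. By homotopy invariance and d\'evissage we may replace it by the classifying stack of the reductive quotient
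$$H=\prod_iGL_{m_i}(L_1[x]/f_i),$$
viewed as an algebraic group over $L_1$. Over $\bar L$ this is a product of general linear groups, on which the Galois group and $\mu_k$ act by permuting the factors. The tensor products of irreducible representations of the factors are permuted accordingly. So the category of representations of $H$ is, $\mu_k$-equivariantly, the category of coherent sheaves with finite support on an \'etale scheme, whose geometric points are the irreducible representations. Again, only the $\mu_k$-fixed part of this scheme contributes.

Let $I_0$ be the union of these fixed parts over all the strata. Extend the universal representation from each stratum to its closure. This gives a class $U_0$ on $\Mc_f\times_LI_0$. It lifts all the $\sK$-groups of the strata, so the boundary maps of the localization sequences vanish. Hence $U_0$ induces isomorphisms $K_i(I_0)\otimes A\to\sK_i(\Mc_f)$. The same holds after any extension of $L$. In particular $\sK_0(\Mc_{\bar f})$ is the permutation module on $I_0(\bar L)$, whence (a).

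In (b), it follows that $U$ is the composition of $U_0$ with a correspondence from $I$ to $I_0$. Such correspondences are the Galois invariant, column-finite matrices over $A$, and they compose as matrices. Ours is invertible by assumption. This proves (b).

For (c), use first the basis of $K^{\C^*}(\Mc_{x^r})$ obtained by extending the irreducible representations from the strata to their closures, and the similar basis of $\sS_j$. The corresponding products are triangular with respect to the fibers of $U_0$, with units on the diagonal. So they form a basis. Since $\Nm_c$ is semilinear, we may replace these bases by any other ones.
\end{proof}

\paragraph{\textbf{5.3.}}
Let $Y$ be a smooth connected variety with trivial $T_k$-action, with a map to the fixed locus $B_n^{\mu_k}$. A \emph{family} over $Y$ is a class $\Xi\in\sK_0(\Mc_Y)$. Since $Y$ is smooth, it has a derived fiber $\Xi_y$ at each geometric point $y$.

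\begin{lem}\label{L:rigid}
Each Galois invariant class in the geometric generic fiber is the fiber of a family. It determines all the other fibers of this family.
\end{lem}

\begin{proof}
The class descends to the generic point by Lemma \ref{L:fiber}(a), and coherent sheaves extend. The difference of two extensions is supported over a proper closed subset $Y_1\subset Y$. After extending the scalars, pull it back to a smooth curve which passes through $y$ and does not map into $Y_1$. We get a class supported over finitely many points. Its fiber at $y$ is zero, because the conormal line of $y$ in the curve is equivariantly trivial.
\end{proof}

For $\eta\in\sS_j$ and $\m$ as above, put $n=j+k|\m|$ and consider the finite map
\begin{equation}\label{E:Y}
Y_\m=\prod_\alpha B_{m_\alpha}\to B_n^{\mu_k},\qquad(g_\alpha)\mapsto x^j\prod_\alpha g_\alpha(x^k)^{r_\alpha}.
\end{equation}
For a geometric point $y=(g_\alpha)$ and a scalar $c$, let $\m(c)$ be the family of the multiplicities of $c$ as a root of the $g_\alpha$. Choose a family $\Xi(\m,\eta)$ over $Y_\m$ whose geometric generic fiber is the Galois invariant class $\eta\otimes\bigotimes_{c\neq0}\Nm_c(\sh^{\m(c)})$. Let
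$$\m\cdot\eta\in\sS_n$$
be its fiber at the origin $(x^{m_\alpha})$ of $Y_\m$. For $\m=0$ this is $\eta$.

\begin{lem}\label{L:stalk}
At every geometric point $y$ of $Y_\m$ we have
$$\Xi(\m,\eta)_y=(\m(0)\cdot\eta)\otimes\bigotimes_{c\neq0}\Nm_c(\sh^{\m(c)}).$$
\end{lem}

\begin{proof}
Let $c_1,\dots,c_s$ be the distinct nonzero roots of the $g_\alpha$, and let $l_i$ be the number of factors of $\sh^{\m(c_i)}$. Translate each factor by its own parameter $u$, and take the Hall product with parameters. We get a class over $\A^{l_i}$, which we represent by a bounded complex $\mathcal F_i$.

Let $Y'\subset Y_{\m(0)}\times\prod_i\A^{l_i}$ be the open set where the following sets are pairwise disjoint: the roots of the polynomial \eqref{E:Y} of the first component, and, for each $i$ and each $\zeta\in\mu_k$, the numbers $\zeta u$ with $u$ a coordinate of $\A^{l_i}$. It maps to $Y_\m$ by adjoining the roots $u^k$. Over $Y'$ we can form the external product of $\Xi(\m(0),\eta)$ with the cyclic powers of the $\mathcal F_i$, the tensor products being derived over $Y'$. Call this family $\Xi'$.

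At the generic point of $Y'$ the parameters are distinct, so the Hall products are external products. Hence $\Xi'$ has the same generic fiber as the pull-back of $\Xi(\m,\eta)$. By Lemma \ref{L:rigid} all their fibers agree. Take the point of $Y'$ whose first component is the origin, and whose coordinates in $\A^{l_i}$ are all equal to one $k$-th root of $c_i$. It lies over $y$, and the fiber of $\Xi'$ there is the right hand side.
\end{proof}

\paragraph{\textbf{5.4.}}
The first part of the next proposition gives $\Tb_n=\men\Tb_n$, and so completes the proof of Theorem \ref{T:comm}. The second part carries the induction.

\begin{prop}
There are subsets $\mathcal H_j\subset\sS_j$ such that, for every $n$,
\begin{enumerate}
\item[(a)] the element $\varpi$ acts invertibly on $\Tb_n\otimes O$,
\item[(b)] the classes $\m\cdot\eta$ with $\eta\in\mathcal H_j$ and $j+k|\m|=n$ form an $A$-basis of $\sS_n$.
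\end{enumerate}
\end{prop}

\begin{proof}
We put $\mathcal H_0=\{1\}$ and argue by induction on $n\geqslant1$.

\vspace{.05in}

\emph{Step 1. Comparison with affine spaces.}
Let $v$ run over the pairs $(\m,\eta)$ as in (b) with $\m\neq0$. They only involve the sets $\mathcal H_j$ with $j<n$. Put $Y_v=Y_\m$. The torus $T$ acts linearly on $Y_v$ so that \eqref{E:Y} is equivariant. The class of the origin in $K^T(Y_v)=R$ is
$$e_v=\prod_\alpha(1-q^k)(1-q^{2k})\cdots(1-q^{m_\alpha k}).$$
It is a polynomial in $q$ divisible by $\varpi$.

By \eqref{E:les}, a unit multiple of $\Xi(\m,\eta)$ is the class of a bounded $T$-equivariant complex on $\Mc_{Y_v}$. We use it as the kernel of a functor $\Phi$ from perfect complexes on $Y_v$ to bounded coherent complexes on $\Mc$. This functor is linear over $B_n$. So it is compatible with the localization sequences over $B_n$, and with \eqref{E:les}. Let $\Mc^\circ\subset\M c$ be the locus where $a$ is not nilpotent. We claim that
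\begin{equation}\label{E:iso}
\Phi:\bigoplus_v\sK_i(Y_v\setminus\{0\})\to\sK_i(\Mc^\circ)\quad\text{is bijective for all }i.
\end{equation}

Outside $B_n^{\mu_k}$ some coordinate of weight $q^j$ with $k\nmid j$ is invertible. So we may replace $B_n$ by $B_n^{\mu_k}$, by Section 5.1. By noetherian induction and passage to the limit over open subsets, it is enough to prove the claim over each schematic point $f\neq x^n$ of $B_n^{\mu_k}$. There $\Phi$ is, up to units, the correspondence given by the fibers of the families $\Xi(\m,\eta)$, over the reduced fiber $I$ of $\bigsqcup Y_v$ at $f$.

Write $\bar f=x^{j'}\prod_{c\neq0}(x^k-c)^{n_c}$, where $j'<n$. A geometric point of $I$ consists of an element $\eta$ of some $\mathcal H_j$, a family $\m(0)$ with $j+k|\m(0)|=j'$, and families $\m(c)$ with $|\m(c)|=n_c$. By Lemma \ref{L:stalk}, Lemma \ref{L:fiber}(c) and part (b) in degree $j'$, the fibers at these points form a basis of $\sK_0(\Mc_{\bar f})$. Now \eqref{E:iso} follows from Lemma \ref{L:fiber}(b).

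\vspace{.05in}

\emph{Step 2. Proof of} (a).
Put $Q'=\bigoplus_vO/e_vO$ and $Q=K^T(\Mc^\circ)\otimes O$. The functor $\Phi$ gives a morphism between the exact sequences
\begin{equation}\label{E:ladder}
\begin{array}{ccccccccc}
0&\to&\bigoplus_ve_vO&\to&\bigoplus_vO&\to&Q'&\to&0\\[2pt]
&&\downarrow&&\downarrow&&\downarrow&&\\[2pt]
0&\to&\Nb_R^n\otimes O&\to&\Cb_R^n\otimes O&\to&Q&\to&0.
\end{array}
\end{equation}
Let $Q[\varpi]$ denote the kernel of $\varpi$ on $Q$. By \eqref{E:les} and \eqref{E:iso}, the map $Q'/\varpi Q'\to Q/\varpi Q$ is bijective, and the map $Q'[\varpi]\to Q[\varpi]$ is onto. It follows that
\begin{equation}\label{E:adic}
Q'/\varpi^lQ'\simeq Q/\varpi^lQ\qquad\text{for all }l\geqslant1.
\end{equation}
Indeed, the surjectivity is clear. If $\Phi(y)=\varpi^lz$ then $y=\varpi y'$ for some $y'$, and $\Phi(y')-\varpi^{l-1}z=\Phi(y'')$ for some $y''\in Q'[\varpi]$. By induction on $l$ we have $y'-y''\in\varpi^{l-1}Q'$. So $y\in\varpi^lQ'$.

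Each ring $O/(e_v,\varpi^l)$ is a localization of $D[t^{\pm1}]$, where $D$ is a quotient of $\Z[q^{\pm1}]$. The leading coefficient of $(t)_n$ is $\pm1$. So $(t)_n$ is not a zero divisor on the modules \eqref{E:adic}. By \eqref{E:tors}, the module $\Tb_n\otimes O$ embeds in $Q$ and is killed by $(t)_n$. Hence it lies in $\bigcap_l\varpi^lQ$. By Lemma \ref{L:fg} and Krull's intersection theorem, it is killed by an element of $1+\varpi(\Vb_n\otimes O)$. This proves (a).

\vspace{.05in}

\emph{Step 3. Proof of} (b).
By Proposition \ref{P:modtors} the $R$-module $\Cb_R^n/\Tb_n$ is free. Together with (a), this shows that $\varpi$ is injective on $\Cb_R^n\otimes O$, and that $\Cb_R^n\otimes A$ is a free $A$-module. The snake lemma for the second row of \eqref{E:ladder} gives an exact sequence
$$0\to Q[\varpi]\to\sS_n\to\Cb_R^n\otimes A\to Q/\varpi Q\to0.$$
The last term is $\bigoplus_vA$, by \eqref{E:adic}. So $\sS_n/Q[\varpi]$ is a projective $A$-module. Since $A$ is local, it is free by Kaplansky's theorem.

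Next, we have $\bigcap_l\varpi^lQ'=0$, because $O$ is local and noetherian. So $Q'\to Q$ is injective by \eqref{E:adic}, and $Q'[\varpi]\to Q[\varpi]$ is bijective. The snake lemma for the first row identifies $Q'[\varpi]$ with the free $A$-module $\bigoplus_ve_vO/\varpi e_vO$. The image of $e_v$ in $\sS_n$ is the fiber of the kernel of $\Phi$ at the origin of $Y_v$, which is a unit multiple of $\m\cdot\eta$. So the classes $\m\cdot\eta$ with $\m\neq0$ form a basis of $Q[\varpi]\subset\sS_n$. We take for $\mathcal H_n$ any lift of a basis of $\sS_n/Q[\varpi]$.
\end{proof}

\end{document}
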